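\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\def\RR{{\mathbb{R}}}
\def\ZZ{{\mathbb{Z}}}
\def\ren{{\RR^N}}
\def\e{\mathrm{e}}
\def\what{\widehat}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\lj}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title[Nonlocal heat equations]
{Nonlocal heat equations:\\ a decay formula for every L\'evy kernel}
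\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the decay of the solutions of $\partial_tu+\lj u=0$ in terms of the kernel, for an arbitrary symmetric L\'evy operator $\lj$ in $\ren$. No monotonicity, isotropy, scaling or absolute continuity is assumed. The logarithm of the decay rate is given, up to absolute constants, by a variational formula over explicit subsolutions, namely theta functions carried by arithmetic progressions. These functions are nearly extremal for the Nash inequality of $\lj$. They yield necessary and sufficient conditions for decay, and for the regularizing effect, at any prescribed power rate. As an application we prove an inverse Littlewood--Offord theorem which holds at all scales, exponentially small probabilities included, and matches its converse up to a constant in the exponent.
\end{abstract}

\maketitle

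%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sect-introduction}

We want to know how fast the solutions to
\begin{equation}\label{eq}
\partial_tu+\lj u=0,\quad x\in\ren,\;t>0,
\end{equation}
decay when $\lj$ is a symmetric L\'evy operator,
\begin{equation}\label{op}
\lj f(x)=\frac12\int_{\ren}\big(2f(x)-f(x+z)-f(x-z)\big)\,\nu(\mathrm dz).
\end{equation}
The measure $\nu$ is symmetric and integrates $|z|^2\wedge1$, and nothing else is required of it. We call it the kernel, the usual example being $\nu=J(z)\d z$. The solution can of course be written as a Fourier integral. That integral, however, does not tell which features of the kernel make the diffusion fast or slow, and this is the question we answer.

Br\"andle and de Pablo \cite{BP} showed, for radial $J$ positive near the origin, that a bound $J(z)\ge c|z|^{-N-\alpha}$ at infinity already forces the decay of the fractional heat equation, and they tied this decay to a restricted Nash inequality. See \cite{CKS,IR} for earlier estimates. Explicit two-sided results are known for regular classes of kernels: isotropic unimodal ones \cite{BGR}, those governed by the concentration function of Pruitt \cite{GS}, and those which are stable-like along subgroups \cite{CKSWZ}. In general the size of the tail gives a wrong prediction, even for bounded radial kernels (Example~\ref{example}). What is missing is the arithmetic of the jumps.

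\medskip

\noindent{\sc About the solution --} We measure the decay by $q(t)=\|u(t)\|_\infty$, where $u$ starts from $\e^{-\pi|x|^2}$; for other data see \eqref{all-data}. We compare $u$ with the functions
$$
\theta_g(z)=\sum_{\ell\in\ZZ^r}\e^{-\pi g(z,\ell)},\qquad
g(z,\ell)=g_0(z-\ell_1v_1-\dots-\ell_rv_r)+g_1(\ell),
$$
where $r\ge0$, $v_j\in\ren$, and $g_0$, $g_1$ are positive definite quadratic forms. Thus $\theta_g$ is a sum of Gaussians centred at the points of a progression. We call $g$ a \emph{gauge} of rank $r$, and say that it is \emph{coarse} if $g_0(z)\le|z|^2$. Its \emph{volume} and its \emph{cost} are
\begin{equation}\label{vol-cost}
V(g)=\int_{\ren}\theta_g,\qquad
\cC(g)=\int_{\ren}\min\{1,|z|_g^2\}\,\nu(\mathrm dz),\qquad
|z|_g^2=\min_{\ell\in\ZZ^r}g(z,\ell).
\end{equation}
The cost is the integral of a nonnegative function against the kernel, so it involves no cancellation. It is elementary that $\e^{-\pi\cC(g)t}\theta_g$ is a subsolution of \eqref{eq}. Hence a gauge of small volume and small cost is an obstruction to decay.

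\medskip

\noindent{\sc Decay estimates --} Our main result, Theorem~\ref{th:main}, says that there are no other obstructions. Put
$$
W(t)=\inf_{g\text{ coarse}}\big\{\log V(g)+\pi t\,\cC(g)\big\},\qquad D(t)=N-\frac{tq'(t)}{q(t)}.
$$
Then, for every dimension, every kernel and every $t>0$,
\begin{equation}\label{formula}
W(t)-CD(t)\le\log\frac1{q(t)}\le W(t)+\frac N2,
\end{equation}
where $C$ is an absolute constant, and gauges of rank at most $CD(t)$ suffice. When $q$ is doubling, $D$ is bounded and \eqref{formula} gives $q$ up to a multiplicative constant. In all cases it gives
\begin{equation}\label{formula-log}
c\,\big(N+W(t)\big)\le N+\log\frac1{q(t)}\le C\,\big(N+W(t)\big),
\end{equation}
see Theorem~\ref{th:formula}.

The closest earlier results belong to the theory of concentration functions. Arak \cite{Arak} bounded the concentration of an infinitely divisible law by the mass of its L\'evy measure outside convex progressions of rank $r$, with constants which grow like $r^{5r/2}$. Tao \cite{Tao}, following \cite{TV,NV}, described the symmetric measures whose convolution powers decay polynomially, even on noncommutative groups. A truncated quadratic cost like \eqref{vol-cost} appears in his theorem, with constants depending on the exponent of the decay. We know of no earlier description that is two-sided beyond the polynomial range.

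\medskip

\noindent{\sc Regularizing effect --} An oscillating example in \cite{BP} shows that the pointwise size of $J$ near the origin does not decide whether solutions become bounded; see \cite{PLQR} for recent work on weakly singular kernels. We prove in Theorem~\ref{th:short} that $\|u(t)\|_\infty\lesssim t^{-d}\|u_0\|_1$ for small times if and only if $V(g)(1+\cC(g))^d$ is bounded away from zero. For short times we treat only power rates. We do not characterize mere boundedness.

\medskip

\noindent{\sc Nash inequalities --} Decay and Nash inequalities are equivalent in great generality \cite{Nash,CKS,Coulhon}, but this leaves open which inequality a given kernel satisfies. Theorem~\ref{th:nash} gives the best one, up to a constant and an arbitrarily small power of the volume, and shows that theta functions attain it. Theorem~\ref{th:power} replaces the sufficient condition of \cite{BP} for decay like $t^{-d}$ by the necessary and sufficient condition $\cC(g)\gtrsim V(g)^{-1/d}$.

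\medskip

\noindent{\sc Littlewood--Offord problem --} Let $a\in\RR^n\setminus\{0\}$, let $\varepsilon_i$ be independent random signs, and let $\rho_0(a)=\max_x\PP(\sum\varepsilon_ia_i=x)$. The inverse Littlewood--Offord problem asks for the structure of $a$ when $\rho_0(a)$ is large. Tao and Vu \cite{TV} and Nguyen and Vu \cite{NV} solved it in the range $\rho_0\ge n^{-A}$. For smaller probabilities there are Diophantine criteria \cite{RV} and counting theorems \cite{FJLS}. Applying our result to an atomic kernel we get, with absolute constants and no restriction on $\rho_0$,
\begin{equation}\label{LO-intro}
\log\frac1{\rho_0(a)}\asymp\min_{U\ni a}\big\{\dim U+\log\det(U\cap\ZZ^n)\big\}.
\end{equation}
The minimum runs over the rational subspaces $U\subset\RR^n$ that contain $a$. Theorem~\ref{th:LO} also covers small ball probabilities. The elementary argument with dissociated sets in \cite{TV} gives \eqref{LO-intro} with a loss of a factor $\log n$, which makes it empty when $\rho_0=\e^{-\delta n}$.

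\medskip

\noindent{\sc Organization of the paper --} Section~\ref{sect:prelim} fixes the notation and proves the easy half of \eqref{formula}. Section~\ref{sect:lattice} deals with finite families of vectors and does not involve the equation. It rests on two deep results, which we quote: the weak polynomial Freiman--Ruzsa theorem \cite{GGMT}, and the covering radius bound for stable lattices which follows from \cite{RS} and the solution of the slicing problem \cite{KL}. The idea of exploiting the small doubling of the level sets of a characteristic function goes back to Hal\'asz \cite{Halasz} and is central in \cite{TV,NV}. We combine it with a determinant functional which is stable under the addition of one vector. In Section~\ref{sect:behaviour} we evaluate this functional on a random sample of the kernel, prove the main theorem, and derive its consequences.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
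\section{Preliminaries. Problem setting}\label{sect:prelim}

The letters $C$ and $c$ denote positive absolute constants, which may change from line to line. In particular they do not depend on $N$, $\nu$ or $t$. We write $X\asymp Y$ for $cY\le X\le CY$.

With the convention $\what f(\xi)=\int f(x)\e^{-2\pi ix\cdot\xi}\d x$, the multiplier and the Dirichlet form of $\lj$ are
$$
m(\xi)=\int_{\ren}\big(1-\cos(2\pi z\cdot\xi)\big)\,\nu(\mathrm dz),\qquad
\cE(f,f)=\int_{\ren}m|\what f|^2\d\xi .
$$
The solution with datum $u_0$ is $u(t)=u_0*\mu_t$, where $\mu_t$ is the probability measure with $\what\mu_t=\e^{-tm}$.

\medskip

\noindent{\sc The decay function --} Let
$$
q(t)=\int_{\ren}\e^{-tm(\xi)-\pi|\xi|^2}\d\xi\in(0,1],\qquad
p(t)=\int_{\ren}\e^{-tm(\xi)}\d\xi\in(0,\infty].
$$
For $u_0=\e^{-\pi|x|^2}$ we have $q(t)=u(0,t)=\|u(t)\|_\infty$. Since $\what\mu_t\ge0$, $p(t)$ is the norm of the solution operator from $L^1$ to $L^\infty$.

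In Theorems~\ref{th:power} and~\ref{th:nash} we shall need the condition
\begin{equation}\label{H}
m(\xi)\ge\kappa>0\qquad\text{for }|\xi|\ge1.
\end{equation}
By the Riemann--Lebesgue lemma it holds whenever $\nu$ has a nontrivial absolutely continuous part, so it holds for all the kernels in \cite{BP}. Under \eqref{H}, Plancherel's theorem gives, for every datum,
\begin{equation}\label{all-data}
\|u(t)\|_2^2\le\e^\pi q(2t)\|u_0\|_1^2+\e^{-2\kappa t}\|u_0\|_2^2,
\end{equation}
and $\|u(t)\|_2^2=q(2t)$ if $\what u_0=\e^{-\pi|\xi|^2/2}$.

\begin{lemma}\label{lem:D}
The function $D(t)=N-tq'(t)/q(t)$ has the following properties.
\begin{enumerate}
\item[(i)] $N\le D(t)\le N+\log(1/q(t))$, and $D(t)\le N+2\log(q(t/2)/q(t))$.
\item[(ii)] Given $t_1,\eta>0$, there is $t\in[\e^{-1/\eta}t_1,t_1]$ with $D(t)\le N+\eta\log(1/q(t_1))$.
\item[(iii)] The set $\{\xi:\,tm(\xi)+\pi|\xi|^2\le2D(t)\}$ has measure at least $q(t)/2$.
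\end{enumerate}
\end{lemma}

\begin{proof}
The function $\log(1/q)$ is nondecreasing, vanishes at $0$, and is concave by H\"older's inequality. This gives (i). The integral of $(D(t)-N)/t$ over the interval in (ii) is at most $\log(1/q(t_1))$, and this gives (ii).

The Gaussian $u_0=\e^{-\pi|x|^2}$ satisfies $-\Delta u_0\le2\pi Nu_0$, and so does $u(t)$. At $x=0$ this says that $\pi|\xi|^2$ has mean at most $N/2$ for the probability density $\e^{-tm-\pi|\xi|^2}/q(t)$. The mean of $tm$ is $D(t)-N$. By Markov's inequality the set in (iii) has probability at least $1/2$, and the density is at most $1/q(t)$.
\end{proof}

\noindent{\sc Subsolutions --} Completing the square shows that the next definition agrees with the one in the Introduction.

\begin{definition}
A \emph{gauge} of rank $r=r(g)\ge0$ is a positive definite quadratic form $g$ on $\ren\times\RR^r$. It is \emph{coarse} if $g(z,0)\le|z|^2$. We put $\theta_g(z)=\sum_{\ell\in\ZZ^r}\e^{-\pi g(z,\ell)}$, and define $|z|_g$, $V(g)$ and $\cC(g)$ by \eqref{vol-cost}.
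\end{definition}

The function $\theta_g$ is in the Schwartz class, and $V(g)\ge1$ if $g$ is coarse. Let $g^*$ be the dual form, whose matrix is the inverse of that of $g$. Poisson summation in $\ell$ gives
\begin{equation}\label{theta-hat}
\what\theta_g(\xi)=(\det g)^{-1/2}\sum_{k\in\ZZ^r}\e^{-\pi g^*(\xi,k)}\ge0 .
\end{equation}
For $0\ne f\in L^1\cap L^2$ we write $\cV(f)=\|f\|_1^2/\|f\|_2^2$.

\begin{lemma}\label{lem:theta}
Every gauge $g$ of rank $r$ satisfies
\begin{equation}\label{sub}
\lj\theta_g\le\pi\cC(g)\theta_g,\qquad\cV(\theta_g)\le2^{(N+r)/2}V(g),\qquad
p(t)\ge\frac{\e^{-\pi t\cC(g)}}{V(g)}.
\end{equation}
If $g$ is coarse, then
\begin{equation}\label{direct}
q(t)\ge\frac{\e^{-\pi t\cC(g)-N/2}}{V(g)}.
\end{equation}
\end{lemma}

\begin{proof}
Choose $\ell_0$ with $g(z,\ell_0)=|z|_g^2$. The parallelogram law and the convexity of the exponential give
$$
\e^{-\pi g(x+z,\ell+\ell_0)}+\e^{-\pi g(x-z,\ell-\ell_0)}\ge2\e^{-\pi|z|_g^2}\e^{-\pi g(x,\ell)}.
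$$
Summing over $\ell$ we get $\theta_g(x+z)+\theta_g(x-z)\ge2\e^{-\pi|z|_g^2}\theta_g(x)$, an inequality of the kind used by Banaszczyk \cite{Ban}. Inserting it in \eqref{op} proves the first estimate. If $g$ is coarse, letting $z\to0$ also yields $-\Delta\theta_g\le2\pi N\theta_g$.

Next, $\|\theta_g\|_2^2\ge V(2g)\ge2^{-(N+r)/2}V(g)$, by \eqref{theta-hat} at $\xi=0$. This is the second estimate.

Finally, $\what\theta_g/\theta_g(0)$ is a probability density, and it is bounded by $V(g)$ because $\theta_g(0)\ge1$. Evaluating the differential inequalities above at $x=0$, we see that for this density $m$ has mean at most $\pi\cC(g)$. In the coarse case $\pi|\xi|^2$ has mean at most $N/2$. Jensen's inequality gives the bounds for $p$ and $q$.
\end{proof}

Gauges of rank zero are ellipsoids, and they only see the size of the jumps. They are not enough.

\begin{example}\label{example}
Let $N=1$, $b_j=2^{2^j}$, and
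$$
J(z)=\chi_{\{|z|<1\}}+\sum_{j\ge1}j^{-2}\chi_{\{||z|-b_j|<1\}}.
$$
A coarse gauge of rank zero is $z^2/V^2$ with $V\ge1$, and its cost is at least $c/\log\log(V+16)$. Restricted to these gauges, the infimum defining $W(t)$ is at least $ct/\log t$ for large $t$. On the other hand,
$$
g(z,\ell)=\frac1r\Big(z-\sum_{j\le r}\ell_jb_j\Big)^2+\sum_{j\le r}\frac{j^2\ell_j^2}{r^2}
$$
has $\cC(g)\le C/r$ and $V(g)\le\sqrt r\prod_{j\le r}(1+r/j)\le C^r$. Taking $r$ close to $\sqrt t$ in \eqref{direct} we obtain $q(t)\ge\e^{-C\sqrt t}$ for $t\ge1$.
\end{example}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lattice inequalities}\label{sect:lattice}

A lattice $\Gamma$ is a discrete subgroup of a Euclidean space. We denote by $\rk\Gamma$ its rank, by $\det\Gamma$ its covolume in its own span, with $\det\{0\}=1$, and by $\Gamma^*$ its dual in that span. Let $\vartheta(\Gamma)=\sum_{y\in\Gamma}\e^{-\pi|y|^2}$. By Poisson summation,
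\begin{equation}\label{poisson}
\vartheta(\Gamma)=\frac{\vartheta(\Gamma^*)}{\det\Gamma}\ge\frac1{\det\Gamma},\qquad
\sum_{y\in\Gamma}\e^{-\pi|y+x|^2}\le\vartheta(\Gamma)\quad\text{for all }x.
\end{equation}
Any two subgroups $\Gamma_1,\Gamma_2$ of a lattice satisfy the submodular inequality of Stuhler and Grayson \cite{Grayson},
\begin{equation}\label{submod}
\det(\Gamma_1\cap\Gamma_2)\det(\Gamma_1+\Gamma_2)\le\det\Gamma_1\det\Gamma_2.
\end{equation}
Indeed, the isomorphism $\Gamma_1/(\Gamma_1\cap\Gamma_2)\to(\Gamma_1+\Gamma_2)/\Gamma_2$ preserves the order of the torsion and does not increase the quotient norms.

An element of a subgroup $M\subset\ZZ^n$ is determined by a suitable fixed set of $\rk M$ coordinates. Since $\sum_{j\in\ZZ}\e^{-\pi(s-j)^2/2}\le1+\sqrt2<\e$ for all $s$, it follows that
\begin{equation}\label{integer}
\sum_{k\in M}\e^{-\frac\pi2|y-k|^2}\le\e^{\rk M}\qquad\text{for all }y\in\RR^n.
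\end{equation}

We now state the two results that we borrow. The first is due to Gowers, Green, Manners and Tao, and relies on a reduction in \cite{GMT}.

\begin{theorem}[{\cite[Theorem 1.3]{GGMT}}]\label{th:PFR}
Let $A$ be a finite nonempty subset of $\ZZ^n$ with $\#(A+A)\le K\#A$, $K\ge2$. There is $A'\subset A$ with $\#A'\ge K^{-C}\#A$ whose affine span has dimension at most $C\log K$.
\end{theorem}

A lattice is \emph{stable} if its determinant is $1$ and all its sublattices have determinant at least $1$. Regev and Stephens-Davidowitz \cite[Section 6.1]{RS} proved that the covering radius of a stable lattice of rank $k$ is at most $CL_k\sqrt k$. Here $L_k$ is the largest isotropic constant of a symmetric convex body of dimension at most $k$. Klartag and Lehec \cite{KL} proved that $L_k\le C$. Together these give the second result.

\begin{theorem}[\cite{RS,KL}]\label{th:cover}
Every point in the span of a stable lattice of rank $k$ is within distance $C\sqrt k$ of the lattice.
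\end{theorem}

We use it through the following reverse Minkowski inequality. The induction is that of \cite{RS}.

\begin{lemma}\label{lem:RM}
Every lattice $\Gamma$ has a sublattice $\Gamma'$, possibly $\{0\}$, such that $\vartheta(\Gamma)\le C_1^{\rk\Gamma}/\det\Gamma'$, where $C_1$ is an absolute constant.
\end{lemma}

\begin{proof}
We use induction on the rank, the case of rank zero being trivial. Let $\Gamma_1$ minimize $(\det\Gamma_1)^{1/\rk\Gamma_1}$ among the nonzero sublattices. Call $\alpha$ the minimum and $k=\rk\Gamma_1$. Then $\Gamma_1=\Gamma\cap\spn\Gamma_1$, and $\alpha^{-1}\Gamma_1$ is stable.

Assume first $\alpha\le1$. The Voronoi cell $P$ of $\Gamma_1$ is symmetric and has volume $\alpha^k$. By Theorem~\ref{th:cover} it lies in the ball of radius $C\sqrt k$. Jensen's inequality gives
$$
\int_P\e^{-\pi|y+x|^2}\d x\ge\alpha^kC_1^{-k}\e^{-\pi|y|^2},\qquad C_1=\e^{\pi C^2}.
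$$
Summing over $y\in\Gamma_1$ we get $\vartheta(\Gamma_1)\le C_1^k/\det\Gamma_1$. Let $\Gamma_2$ be the projection of $\Gamma$ onto $\Gamma_1^\perp$. By \eqref{poisson}, $\vartheta(\Gamma)\le\vartheta(\Gamma_1)\vartheta(\Gamma_2)$. Take the sublattice $\Gamma_2'$ given by the induction hypothesis. Its preimage $\Gamma'$ in $\Gamma$ has determinant $\det\Gamma_1\det\Gamma_2'$, and we are done.

If $\alpha>1$ we apply the first case to $\alpha^{-1}\Gamma$, all of whose sublattices have determinant at least $1$. Then $\vartheta(\Gamma)\le\vartheta(\alpha^{-1}\Gamma)\le C_1^{\rk\Gamma}$, and we take $\Gamma'=\{0\}$.
\end{proof}

\noindent{\sc A determinant functional --} Let $\omega=(z_1,\dots,z_n)$, $n\ge0$, be a family of vectors in $\ren$, with repetitions allowed. On $\ren\times\RR^n$ we consider the positive definite form
$$
Q_\omega(\xi,k)=|\xi|^2+\sum_{i=1}^n(z_i\cdot\xi-k_i)^2 .
$$
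For a subgroup $M\subset\ZZ^n$ with basis $b_1,\dots,b_r$, let $Q_{\omega,M}(\xi,s)=Q_\omega(\xi,\sum s_jb_j)$, and define
$$
h_\omega(M)=\tfrac12\log\det Q_{\omega,M},\qquad g_{\omega,M}=Q_{\omega,M}^* .
$$
We write $|z|_{\omega,M}$ for $|z|_g$ with $g=g_{\omega,M}$. It is the least norm, with respect to $Q_\omega$, of a linear functional on $\ren\times\spn M$ of the form
\begin{equation}\label{functional}
(\xi,k)\mapsto z\cdot\xi-\ell(k),\qquad\text{with $\ell$ linear and }\ell(M)\subset\ZZ .
\end{equation}
Since $Q_\omega\ge|\xi|^2$, the gauge $g_{\omega,M}$ is coarse. By \eqref{theta-hat} and \eqref{integer},
\begin{equation}\label{vol-h}
V(g_{\omega,M})=\e^{h_\omega(M)}\sum_{k\in M}\e^{-\pi|k|^2}\le\e^{h_\omega(M)+\rk M}.
\end{equation}

There are two ways to compute $\e^{-h_\omega(M)}=\iint\e^{-\pi Q_{\omega,M}}\d\xi\d s$. Let $A$ be the matrix with rows $z_i$, and $\Pi$ the orthogonal projection of $\RR^n$ onto $M^\perp$. Integrating first in $s$ we find
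\begin{equation}\label{h1}
h_\omega(M)=\log\det M+\tfrac12\log\det(I+A^T\Pi A)\ge\log\det M\ge0.
\end{equation}
Now give $\RR^n$ the Euclidean structure $k\mapsto\min_\xi Q_\omega(\xi,k)$, and denote by $\det_\omega$ and $\vartheta_\omega$ the corresponding determinant and Gaussian sum. Integrating first in $\xi$ we find
\begin{equation}\label{h2}
\begin{gathered}
h_\omega(M)=h_\omega(0)+\log{\det}_\omega M,\\
\sum_{k\in M}\int_{\ren}\e^{-\pi Q_\omega(\xi,k)}\d\xi=\e^{-h_\omega(0)}\vartheta_\omega(M).
\end{gathered}
\end{equation}

For $\lambda>0$ we put
$$
f_\lambda(M)=h_\omega(M)+\lambda\rk M,\qquad F_\lambda(\omega)=\min_{M\subset\ZZ^n}f_\lambda(M).
$$
The minimum is attained, by \eqref{h1}, because $\ZZ^n$ has finitely many subgroups of bounded determinant. The function $F_\lambda$ is Borel, nonnegative, and independent of the order of the vectors. By \eqref{submod} and \eqref{h2},
\begin{equation}\label{submod-f}
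f_\lambda(M_1\cap M_2)+f_\lambda(M_1+M_2)\le f_\lambda(M_1)+f_\lambda(M_2).
\end{equation}

We first show that $\e^{-F_\lambda}$ can be compared with a Fourier integral. Let $\langle s\rangle=\dist(s,\ZZ)$ and
\begin{gather*}
I(\omega)=\int_{\ren}\exp\Big(-\pi|\xi|^2-\frac\pi2\sum_i\langle z_i\cdot\xi\rangle^2\Big)\d\xi,\\
S_R(\omega)=\Big\{\xi:\ |\xi|^2+\sum_i\langle z_i\cdot\xi\rangle^2\le R^2,\quad\langle z_i\cdot\xi\rangle\le\tfrac15\ \text{ for all }i\Big\}.
\end{gather*}

\begin{proposition}\label{pro:finite}
There is an absolute constant $C_2>0$ such that, for every family $\omega$ and every $R>0$,
$$
(2K)^{-C_2}|S_R(\omega)|\le\e^{-F_2(\omega)}\le\e^{-F_1(\omega)}\le I(\omega),\qquad
K=\frac{\e^{4\pi R^2}I(\omega)}{|S_R(\omega)|}.
$$
\end{proposition}

\begin{proof}
By \eqref{poisson} and \eqref{h2}, $\e^{-h_\omega(M)}\le\sum_{k\in M}\int\e^{-\pi Q_\omega(\xi,k)}\d\xi$. We have
$$
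\pi Q_\omega(\xi,k)\ge\pi|\xi|^2+\frac\pi2\sum_i\langle z_i\cdot\xi\rangle^2+\frac\pi2|A\xi-k|^2 .
$$
Hence \eqref{integer} gives $\e^{-h_\omega(M)}\le\e^{\rk M}I(\omega)$, which is the last inequality. The middle one is obvious.

We turn to the first. The set $S=S_R(\omega)$ is a neighbourhood of the origin, and $|S|\le\e^{\pi R^2}I(\omega)$. Thus $K$ is finite and $K\ge\e^{3\pi R^2}$. We lift $S$ to
$$
\widetilde S=\big\{(\xi,k)\in\ren\times\ZZ^n:\ Q_\omega(\xi,k)\le R^2,\quad|z_i\cdot\xi-k_i|\le\tfrac15\ \text{ for all }i\big\},
$$
and we use in $\ren\times\ZZ^n$ the product of Lebesgue measure and counting measure. On $\widetilde S+\widetilde S$ we have $Q_\omega\le4R^2$ and $|z_i\cdot\xi-k_i|\le2/5$. So on this set $k$ is determined by $\xi$, and $|z_i\cdot\xi-k_i|=\langle z_i\cdot\xi\rangle$. Therefore
$$
|\widetilde S|=|S|,\qquad|\widetilde S+\widetilde S|\le\e^{4\pi R^2}I(\omega)=K|S|.
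$$

Both $\widetilde S$ and $\widetilde S+\widetilde S$ are finite unions of compact convex sets. Their measures are thus the limits, as $\epsilon\to0$, of $\epsilon^N$ times their number of points in $\epsilon\ZZ^N\times\ZZ^n$. Consequently $A_\epsilon=\widetilde S\cap(\epsilon\ZZ^N\times\ZZ^n)$ satisfies $\#(A_\epsilon+A_\epsilon)\le2K\#A_\epsilon$ for small $\epsilon$. Let $A_\epsilon'$ be the subset given by Theorem~\ref{th:PFR}, and $M_0$ the group generated by the $k$-components of its points. Then
$$
\rk M_0\le1+C\log(2K)\le C\log(2K).
$$
Only finitely many $k$ occur in $\widetilde S$, so we may assume that $M_0$ is the same along a sequence $\epsilon\to0$. In the limit, $|\widetilde S\cap(\ren\times M_0)|\ge(2K)^{-C}|S|$. By \eqref{h2},
$$
\e^{-h_\omega(0)}\vartheta_\omega(M_0)\ge\e^{-\pi R^2}(2K)^{-C}|S|.
$$
Lemma~\ref{lem:RM} provides $M\subset M_0$ with $\e^{-h_\omega(M)}\ge C_1^{-\rk M_0}\e^{-h_\omega(0)}\vartheta_\omega(M_0)$. Since $\rk M\le\rk M_0\le C\log(2K)$ and $\e^{\pi R^2}\le K$, we conclude that $\e^{-f_2(M)}\ge(2K)^{-C_2}|S|$.
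\end{proof}

\noindent{\sc Adding one vector --} Let $\omega'=(\omega,z)$. Take a subgroup $M'\subset\ZZ^{n+1}$ and let $M''\subset\ZZ^n$ be its projection. There are two cases.

If the projection is injective, then $M'$ is the graph of a homomorphism $\ell:M''\to\ZZ$, and $Q_{\omega'}=Q_\omega+\phi^2$ on $\ren\times\spn M'$, where $\phi$ is the functional \eqref{functional}. The formula for the determinant of a rank one perturbation gives
\begin{equation}\label{graph}
\rk M'=\rk M'',\qquad h_{\omega'}(M')=h_\omega(M'')+\tfrac12\log(1+\|\phi\|^2),
\end{equation}
where $\|\phi\|$ is the norm of $\phi$ on $\ren\times\spn M''$ with respect to $Q_\omega$.

Otherwise the kernel of the projection is $\{0\}\times j\ZZ$ for some $j\ge1$. Integrating first in that direction we get
\begin{equation}\label{vertical}
\rk M'=\rk M''+1,\qquad h_{\omega'}(M')=h_\omega(M'')+\log j .
\end{equation}

In both cases it follows that
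\begin{equation}\label{monotone}
F_\lambda(\omega,z)\ge F_\lambda(\omega).
\end{equation}

The next lemma is the key to passing from finite families to measures. It says that all the vectors which barely increase $F_2$ are short for one and the same gauge. To obtain this we use a larger value of $\lambda$, which breaks the ties among the almost minimizers of $f_2$.

\begin{lemma}\label{lem:stable}
Let $M$ be a minimizer of $f_3$ for the family $\omega$. Then, for every $z\in\ren$,
$$
\min\{1,|z|_{\omega,M}^2\}\le10\,(1-\e^{-\delta}),\qquad\delta=F_2(\omega,z)-F_2(\omega).
$$
\end{lemma}

\begin{proof}
We may assume $0\le\delta<\log2$. Let $M'$ be a minimizer for $F_2(\omega,z)$, and $M''$ its projection. Case \eqref{vertical} would give $\delta\ge2$, so we are in case \eqref{graph}, and
$$
f_2(M'')+\tfrac12\log(1+\|\phi\|^2)=F_2(\omega)+\delta .
$$
Hence $f_2(M'')\le F_2(\omega)+\delta$ and $\|\phi\|^2\le\e^{2\delta}-1\le5\delta$.

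We claim that $M\subset M''$. Since $f_2(M+M'')\ge F_2(\omega)$, inequality \eqref{submod-f} gives
\begin{equation}\label{intersection}
f_2(M\cap M'')\le f_2(M)+\delta .
\end{equation}
If $M\cap M''$ had smaller rank than $M$, we would get $f_3(M\cap M'')\le f_3(M)+\delta-1$, against the minimality of $M$. So the ranks agree, and \eqref{intersection} says that the index of $M\cap M''$ in $M$ is at most $\e^\delta<2$. This proves the claim.

Restricting $\phi$ to $\ren\times\spn M$ we obtain $|z|_{\omega,M}^2\le5\delta\le10(1-\e^{-\delta})$.
\end{proof}

The following converse will only be used in Subsection~\ref{subsect:LO}.

\begin{lemma}\label{lem:converse}
For every $\omega$, every $M$ and all $y_1,\dots,y_l\in\ren$,
$$
F_1(y_1,\dots,y_l)\le h_\omega(M)+\rk M+\sum_{i=1}^l\min\{1,|y_i|_{\omega,M}^2\}.
$$
\end{lemma}

\begin{proof}
Let $\omega'=(\omega,y_1)$. If $|y_1|_{\omega,M}<1$, take as $M'$ the graph of an optimal $\ell$ in \eqref{functional}. Otherwise take $M'=M\times\ZZ$. By \eqref{graph} and \eqref{vertical}, $h+\rk$ increases by at most $\min\{1,|y_1|^2_{\omega,M}\}$. Moreover $|y|_{\omega',M'}\le|y|_{\omega,M}$ for all $y$, as we see by composing \eqref{functional} with the projection and using $Q_{\omega'}\ge Q_\omega$. We may therefore repeat the step with $y_2,\dots,y_l$. This bounds $F_1(\omega,y_1,\dots,y_l)$, and \eqref{monotone} allows us to remove $\omega$.
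\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Behaviour of the solutions}\label{sect:behaviour}

\subsection{Structure of the kernel}\label{subsect:structure}

We can now prove the main result of the paper.

\begin{theorem}\label{th:main}
Let $\nu$ be a symmetric L\'evy measure in $\ren$ and let $t>0$. There is a coarse gauge $g$ such that
\begin{equation}\label{main}
r(g)\le CD(t),\qquad t\,\cC(g)\le CD(t),\qquad V(g)\le\frac{\e^{CD(t)}}{q(t)},
\end{equation}
where $C$ is an absolute constant. It can be taken of the form $g=g_{\omega,M}$, with $h_\omega(M)+\rk M\le\log(1/q(t))+CD(t)$.
\end{theorem}

\begin{proof}
We write $q=q(t)$ and $D=D(t)\ge1$.

\smallskip
\noindent\emph{Step 1. Reduction to finite measures.} Restrict $\nu$ to $\{|z|>\epsilon\}$. This increases $q$. By dominated convergence, for small $\epsilon$ it replaces $D$ by a number not larger than $2D$. The jumps we have removed contribute at most $t\int_{|z|\le\epsilon}|z|^2\nu(\mathrm dz)$ to $t\,\cC(g)$, for every coarse gauge, and this is at most $1$ for small $\epsilon$. So we may assume that $\nu$ is finite.

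\smallskip
\noindent\emph{Step 2. A random sample of the kernel.} For $\tau\in[20t,40t]$, let $\omega$ be a Poisson process of intensity $\tau\nu$. That is, $\omega$ consists of a Poisson number, of mean $\tau\nu(\ren)$, of independent vectors with law proportional to $\nu$. Put $\Psi_\lambda(\tau)=\EE\,\e^{-F_\lambda(\omega)}$. We claim that
\begin{equation}\label{Psi}
\e^{-CD}q\le\Psi_2(\tau)\le\Psi_1(\tau)\le q .
\end{equation}

Let $m_0(\xi)=\int\langle z\cdot\xi\rangle^2\nu(\mathrm dz)$, so that $8m_0\le m\le2\pi^2m_0\le20m_0$. We use the exponential formula for Poisson processes and the inequality $1-\e^{-\pi s/2}\ge s$, valid for $0\le s\le1/4$. They give
$$
\EE\,I(\omega)\le\int_{\ren}\e^{-\pi|\xi|^2-\tau m_0(\xi)}\d\xi\le q .
$$
By Proposition~\ref{pro:finite}, this proves the upper bound in \eqref{Psi}.

For the lower bound take $R^2=21D$ and let $\xi$ satisfy $tm(\xi)+\pi|\xi|^2\le2D$. Then $|\xi|^2\le D$ and $\tau m_0(\xi)\le10D$. The number of points of $\omega$ with $\langle z\cdot\xi\rangle>1/5$ is a Poisson variable with mean at most $250D$, so it vanishes with probability at least $\e^{-250D}$. The sum of $\langle z\cdot\xi\rangle^2$ over the remaining points is independent of this number and has mean at most $10D$. It is therefore at most $20D$ with probability at least $1/2$. Thus $\PP(\xi\in S_R(\omega))\ge\frac12\e^{-250D}$, and Lemma~\ref{lem:D}(iii) gives
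$$
\EE|S_R(\omega)|\ge\tfrac14\e^{-250D}q .
$$
The first inequality in Proposition~\ref{pro:finite} can be written as
$$
|S_R(\omega)|^{1+C_2}\le\big(2\e^{4\pi R^2}I(\omega)\big)^{C_2}\e^{-F_2(\omega)} .
$$
By H\"older's inequality, $(\EE|S_R(\omega)|)^{1+C_2}\le(2\e^{84\pi D}q)^{C_2}\Psi_2(\tau)$. This completes the proof of \eqref{Psi}.

\smallskip
\noindent\emph{Step 3. Choice of the sample.} Let $\delta_\omega(z)=F_2(\omega,z)-F_2(\omega)\ge0$. Differentiating the series which defines $\Psi_2$ we get
$$
-\Psi_2'(\tau)=\EE\Big[\e^{-F_2(\omega)}\int_{\ren}\big(1-\e^{-\delta_\omega(z)}\big)\nu(\mathrm dz)\Big].
$$
By \eqref{Psi} and the mean value theorem, there is $\tau\in[20t,40t]$ with $-t\Psi_2'(\tau)\le CD\,\Psi_2(\tau)$. We fix this $\tau$ and consider the probability measure with density $\e^{-F_2(\omega)}/\Psi_2(\tau)$ with respect to the law of $\omega$. For this measure the three nonnegative variables
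$$
\e^{F_2(\omega)},\qquad\e^{F_2(\omega)-F_1(\omega)},\qquad t\int_{\ren}\big(1-\e^{-\delta_\omega(z)}\big)\nu(\mathrm dz)
$$
have means at most $\e^{CD}/q$, $\e^{CD}$ and $CD$, respectively. By Markov's inequality there is a family $\omega$ for which each of them is at most four times its bound. Hence
\begin{equation}\label{good}
\begin{gathered}
F_2(\omega)\le\log(1/q)+CD,\qquad F_2(\omega)-F_1(\omega)\le CD,\\
t\int_{\ren}\big(1-\e^{-\delta_\omega(z)}\big)\nu(\mathrm dz)\le CD .
\end{gathered}
\end{equation}

\smallskip
\noindent\emph{Step 4. The gauge.} For this family let $M$ minimize $f_3$, let $M_2$ minimize $f_2$, and set $g=g_{\omega,M}$. From $F_1\le F_2-\rk M_2$, $F_3\le F_2+\rk M_2$ and $F_2\le F_3-\rk M$ we deduce
$$
\rk M\le F_3-F_2\le F_2-F_1\le CD .
$$
Therefore $h_\omega(M)+\rk M\le F_3\le\log(1/q)+CD$, and \eqref{vol-h} gives the bound for $V(g)$. The bound for $t\,\cC(g)$ follows from Lemma~\ref{lem:stable} and the last inequality in \eqref{good}.
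\end{proof}

\subsection{Short-time behaviour}\label{subsect:short}

Theorem~\ref{th:main} can be applied at any resolution, and this lets us study small scales as well. Here the gauges need not be coarse.

\begin{theorem}\label{th:short}
Let $\nu$ be any symmetric L\'evy measure and let $d>0$. The following conditions are equivalent.
\begin{enumerate}
\item[(a)] There is $A>0$ such that $\|u(t)\|_\infty\le At^{-d}\|u_0\|_1$ for all $u_0\in L^1(\ren)$ and $0<t\le1$.
\item[(b)] There is $b>0$ such that $V(g)(1+\cC(g))^d\ge b$ for every gauge $g$.
\item[(c)] Condition {\rm(b)} holds for the gauges of rank at most $C(N+d)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Condition (a) means $p(t)\le At^{-d}$ for $t\le1$. It implies (b) by \eqref{sub} with $t=1/(1+\cC(g))$, and (b) trivially implies (c).

Assume (c), and let $q_\epsilon(t)=\int\e^{-tm-\pi\epsilon^2|\xi|^2}\d\xi$, which increases to $p(t)$ as $\epsilon\to0$. Since $q_\epsilon\le\epsilon^{-N}$, the function $t^d\e^{-t}q_\epsilon(t)$ attains its maximum at some $s>0$. There $0\le-sq_\epsilon'(s)/q_\epsilon(s)=d-s$.

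The image of $\nu$ under $z\mapsto z/\epsilon$ has decay function $\epsilon^Nq_\epsilon$, so for this measure $D(s)\le N+d$. We apply Theorem~\ref{th:main} to it and undo the scaling, which multiplies volumes by $\epsilon^N$. We obtain a gauge with
$$
r(g)\le C(N+d),\qquad\cC(g)\le\frac{C(N+d)}s,\qquad V(g)\le\frac{\e^{C(N+d)}}{q_\epsilon(s)} .
$$
As $s\le d$, condition (c) shows that $s^dq_\epsilon(s)$ is bounded in terms of $N$, $d$ and $b$ only. The same bound holds for $t^d\e^{-t}q_\epsilon(t)$ at every $t>0$, and we let $\epsilon\to0$.
\end{proof}

\subsection{Long-time behaviour}\label{subsect:long}

We begin with the formula announced in the Introduction.

\begin{theorem}\label{th:formula}
Estimates \eqref{formula} and \eqref{formula-log} hold for every symmetric L\'evy measure in $\ren$ and every $t>0$. Moreover, if $q(t/2)\le Aq(t)$, then
$$
\e^{-N/2}\e^{-W(t)}\le q(t)\le(\e^NA)^C\e^{-W(t)} .
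$$
\end{theorem}

\begin{proof}
The upper bound in \eqref{formula} is \eqref{direct}, and the lower bound follows from \eqref{main}. The other assertions follow from the two upper bounds for $D(t)$ in Lemma~\ref{lem:D}(i).
\end{proof}

\begin{remark}
If $\nu$ is supported in $\ZZ^N$, then $q(t)=\sum_y\mu_t(\{y\})\e^{-\pi|y|^2}$ lies between $\mu_t(\{0\})$ and $\e^N\mu_t(\{0\})$. So \eqref{formula-log} also determines the return probability of every symmetric continuous time random walk on $\ZZ^N$.
\end{remark}

To pass to Nash inequalities we use the following observation. Assume \eqref{H}, let $0\ne f\in L^1\cap L^2$, and put $\lambda=\cE(f,f)/\|f\|_2^2$. This number is positive, because $m>0$ almost everywhere. If $\lambda<\kappa/2$, the set $\{m\le2\lambda\}$ lies in the unit ball and carries at least half of the integral of $|\what f|^2$. Since $|\what f|\le\|f\|_1$, its measure is at least $1/(2\cV(f))$. Hence
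\begin{equation}\label{q-f}
q(t)\ge\frac{\e^{-4-2\lambda t}}{\cV(f)}\qquad\text{for all }t>0 .
\end{equation}

\begin{theorem}\label{th:power}
Let $\nu$ be any symmetric L\'evy measure and let $d>0$. The following conditions are equivalent.
\begin{enumerate}
\item[(a)] There is $A>0$ such that $q(t)\le At^{-d}$ for all $t>0$.
\item[(b)] There is $b>0$ such that $\cC(g)\ge bV(g)^{-1/d}$ for every coarse gauge $g$.
\item[(c)] Condition {\rm(b)} holds for the coarse gauges of rank at most $C(N+d)$.
\end{enumerate}
Under \eqref{H} they are also equivalent to the restricted Nash inequality:
\begin{enumerate}
\item[(d)] There is $B>0$ such that $\cE(f,f)\ge B\|f\|_2^2\min\{1,\|f\|_2^{2/d}\}$ for all $f\in L^1\cap L^2$ with $\|f\|_1=1$.
\end{enumerate}
\end{theorem}

\begin{proof}
If (a) holds, then $\nu\ne0$ and $\cC(g)>0$ by \eqref{direct}. Taking $t=1/\cC(g)$ in \eqref{direct} we get (b), which implies (c).

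Suppose that (a) fails. Given $A$ large, let $t$ be the first time at which $t^dq(t)=A$. The derivative of $t^dq(t)$ is nonnegative there, so $D(t)\le N+d$. Theorem~\ref{th:main} gives a coarse gauge of rank at most $C(N+d)$ with
$$
V(g)\,\cC(g)^d\le\e^{C(N+d)}\big(C(N+d)\big)^d/A .
$$
Since $A$ is arbitrary, (c) fails.

Now assume \eqref{H}. Condition (a) implies (d) by \eqref{q-f} with $t=1/\lambda$, the case $\lambda\ge\kappa/2$ being trivial. The converse is Nash's argument. For the solution with $\what u_0=\e^{-\pi|\xi|^2/2}$ we have $\|u(t)\|_1=1$ and $y(t)=\|u(t)\|_2^2=q(2t)\le1$. Then (d) gives $y'\le-2By^{1+1/d}$, and (a) follows.
\end{proof}

\begin{remark}
The set $\{|z|_g\le1\}$ has measure at most $\e^\pi V(g)$. It therefore misses half of the annulus $R<|z|<2R$ when $R$ is a large multiple of $V(g)^{1/N}$. If $J$ is bounded below by a multiple of $|z|^{-N-\alpha}$ at infinity, this gives (b) with $d=N/\alpha$, which is the exponent in \cite{BP}.
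\end{remark}

For a general kernel the best Nash inequality need not be of power type. It is described by the nonincreasing function
$$
\Lambda(v)=\inf\big\{\cC(g):\ g\text{ coarse},\ 2^{r(g)}V(g)\le v\big\},\qquad v\ge1 .
$$

\begin{theorem}\label{th:nash}
Assume \eqref{H} and let $0<\epsilon<1$. There is $c_\epsilon>0$, depending only on $\epsilon$, such that every $0\ne f\in L^1\cap L^2$ satisfies
\begin{equation}\label{nash}
\cE(f,f)\ge c_\epsilon\|f\|_2^2\min\Big\{\kappa,\ \Lambda\big(\e^{CN}\max\{1,\cV(f)\}^{1+\epsilon}\big)\Big\}.
\end{equation}
Conversely, for every $v\ge1$ there is a theta function $f=\theta_g$ with $\cV(f)\le2^{N/2}v$ and $\cE(f,f)\le4\Lambda(v)\|f\|_2^2$.
\end{theorem}

\begin{proof}
We may assume $\lambda=\cE(f,f)/\|f\|_2^2<\kappa/2$. Let $L=N+\log_+\cV(f)$, $0<\eta<1$ and $t_1=\eta L/\lambda$. By \eqref{q-f},
$$
\log(1/q(t_1))\le\log_+\cV(f)+2\eta L+4\le7L .
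$$
Lemma~\ref{lem:D}(ii) gives $t\in[\e^{-1/\eta}t_1,t_1]$ with $D(t)\le N+7\eta L$, and we have $q(t)\ge q(t_1)$. The gauge of Theorem~\ref{th:main} at this time satisfies
$$
\log\big(2^{r(g)}V(g)\big)\le(1+C\eta)\log_+\cV(f)+CN,\qquad\cC(g)\le C\eta^{-1}\e^{1/\eta}\lambda .
$$
Choosing $\eta=\epsilon/C$ we obtain \eqref{nash}.

For the converse, note that $\Lambda(v)>0$ by \eqref{direct}, since $q(t)\to0$ as $t\to\infty$. Choose $g$ in the definition of $\Lambda(v)$ with $\pi\cC(g)\le4\Lambda(v)$, and apply the first two estimates in \eqref{sub}.
\end{proof}

Since only the size of the Dirichlet form matters, Theorem~\ref{th:nash} remains true, with other constants, for every form comparable to $\cE$. This includes operators with measurable coefficients.

\subsection{Concentration estimates for random sums}\label{subsect:LO}

Let $a\in\RR^n$, and let $\varepsilon=(\varepsilon_1,\dots,\varepsilon_n)$ be uniformly distributed in $\{-1,1\}^n$. We put
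$$
\rho(a)=\sup_{x\in\RR}\PP(|\varepsilon\cdot a-x|\le1),\qquad
\rho_0(a)=\max_{x\in\RR}\PP(\varepsilon\cdot a=x).
$$
A subspace $U\subset\RR^n$ is \emph{rational} if it is spanned by integer vectors, and $U=\{0\}$ is allowed. Its \emph{height} is $H(U)=\det(U\cap\ZZ^n)$.

\begin{theorem}\label{th:LO}
For every $n$ and every $a\in\RR^n$,
\begin{equation}\label{LO-ball}
1+\log\frac1{\rho(a)}\asymp1+\min_U\Big\{\dim U+\log H(U)+\log\big(1+\dist(a,U)\big)\Big\},
\end{equation}
where $U$ runs over the rational subspaces of $\RR^n$. If $a\ne0$, then
\begin{equation}\label{LO-point}
\log\frac1{\rho_0(a)}\asymp\min_{U\ni a}\big\{\dim U+\log H(U)\big\}.
\end{equation}
\end{theorem}

\begin{proof}
We first show that structure implies concentration. Let $U$ be rational of dimension $r$, let $M=U\cap\ZZ^n$, and let $P$ be the orthogonal projection onto $U$. Then $P\varepsilon\in M^*$ and $\EE|P\varepsilon|^2=r$. So with probability at least $1/2$ the vector $P\varepsilon$ belongs to $\{y\in M^*:|y|^2\le2r\}$. By \eqref{poisson} and \eqref{integer}, the number of points in this set is at most
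$$
\e^{2\pi r}\vartheta(M^*)=\e^{2\pi r}H(U)\vartheta(M)\le\e^{8r}H(U).
$$
If $a\in U$, then $\varepsilon\cdot a=P\varepsilon\cdot a$, and therefore $\rho_0(a)\ge\e^{-8r}/(2H(U))$. In general, Chebyshev's inequality gives $|\varepsilon\cdot a-P\varepsilon\cdot a|\le2\dist(a,U)$ with probability at least $3/4$. Hence
$$
\rho(a)\ge\frac{\e^{-8r}}{8H(U)(1+\dist(a,U))}.
$$
This proves one inequality in each of \eqref{LO-ball} and \eqref{LO-point}.

For the inverse theorem take $N=1$ and $\nu=\frac18\sum_{a_i\ne0}(\delta_{2a_i}+\delta_{-2a_i})$. Since $|\cos y|\le\exp(-\frac14(1-\cos2y))$, we have
$$
\rho(a)\le\e^\pi\sup_x\EE\,\e^{-\pi(\varepsilon\cdot a-x)^2}
\le\e^\pi\int_\RR\prod_i|\cos(2\pi a_i\xi)|\,\e^{-\pi\xi^2}\d\xi\le\e^\pi q(1).
$$
Thus $\log(1/q(1))\le L$ and $D(1)\le2L$, where $L=\pi+\log(1/\rho(a))$. Theorem~\ref{th:main} at $t=1$ provides $\omega$ and $M$ with
$$
h_\omega(M)+\rk M\le CL,\qquad\sum_i\min\{1,|2a_i|_{\omega,M}^2\}\le CL .
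$$
By Lemma~\ref{lem:converse}, $F_1(2a_1,\dots,2a_n)\le CL$. Let $M_1\subset\ZZ^n$ be a minimizer for this quantity and $U=\spn M_1$. Since $H(U)\le\det M_1$, formula \eqref{h1} gives
$$
\dim U+\log H(U)+\tfrac12\log\big(1+4\dist(a,U)^2\big)\le CL .
$$
This completes the proof of \eqref{LO-ball}.

Finally let $a\ne0$, so that $\rho_0(a)\le1/2$. For every $j\ge1$ we have $\rho(ja)\ge\rho_0(a)$. By \eqref{LO-ball} there is a rational subspace $U_j$ with
$$
\dim U_j+\log H(U_j)+\log\big(1+j\dist(a,U_j)\big)\le C\log(1/\rho_0(a)).
$$
There are finitely many rational subspaces of bounded height, so one of them occurs for infinitely many $j$. That subspace contains $a$, and \eqref{LO-point} follows.
\end{proof}

In particular, if $\rho_0(a)\ge\e^{-\delta n}$, then $a$ lies in a rational subspace of dimension at most $C\delta n$ and height at most $\e^{C\delta n}$. Conversely, every vector in such a subspace has $\rho_0\ge\e^{-C'\delta n}$, with $C'$ absolute.

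%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
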